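\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bF}{\mathbf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{An exact large gap expansion of the Bessel-kernel determinant and of its analogues for all $\beta>0$}
\author{Claude}
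\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P_\beta^{(\alpha)}(R)$ be the hard edge gap probability of the Laguerre $\beta$-ensemble. For $\beta=2$ it is the Fredholm determinant of the Bessel kernel on $[0,R]$. We show that its known asymptotics as $R\to\infty$ is the beginning of an identity,
$$
P_\beta^{(\alpha)}(R)=e^{-\beta R^2/8}\sum_{k=0}^\infty C_k^\pm\,e^{(\alpha-2k)R}\,R^{\rho_k}\,\Phi_k^\pm(R),
$$
which holds for all $\beta>0$, $\alpha>-1$ and $R>0$. The functions $\Phi_k^\pm$ are the lateral Borel sums of recursively defined series $1+O(1/R)$, and every constant $C_k^\pm$ is evaluated in terms of the Barnes double gamma function. The series converges faster than any geometric series, and it continues the gap probability to all complex $\alpha$ and to $\Re R>0$.
\end{abstract}

\section{Introduction}\label{s1}

For $\Re\alpha>-1$ consider the Bessel kernel and its Fredholm determinant,
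$$
B_\alpha(x,y)=\int_0^1t\sqrt{xy}\,J_\alpha(tx)J_\alpha(ty)\,dt,\qquad
P^{(\alpha)}(R)=\det(I-B_\alpha)|_{L^2[0,R]} .
$$
Ehrhardt \cite{E} proved for $|\Re\alpha|<1$ that
\begin{equation}\label{f.E}
P^{(\alpha)}(R)\sim e^{-R^2/4+\alpha R}\,R^{-\alpha^2/2}\,\frac{G(1+\alpha)}{(2\pi)^{\alpha/2}},\qquad R\to\infty,
\end{equation}
where $G$ is the Barnes function. Our aim is to replace (\ref{f.E}) by an exact formula, and to do this for every value of the Dyson index $\beta$.

For $\beta>0$ and $\alpha>-1$, the Laguerre $\beta$-ensemble consists of $n$ positive random points with joint density proportional to $\prod_jx_j^\alpha e^{-\beta x_j/2}\prod_{i<j}|x_i-x_j|^\beta$. The limit
$$
P^{(\alpha)}_\beta(R)=\lim_{n\to\infty}\mathrm{Prob}\Big(\min_jx_j>\frac{R^2}{4n}\Big)
$$
exists \cite{RR}, and $P_2^{(\alpha)}=P^{(\alpha)}$ \cite{F93,TW}. Throughout the paper
$$
\kappa=2/\beta,\qquad\tau=\beta/2 .
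$$
We write $G_\beta(z)$ for the double gamma function $G(z;\tau)$ of Barnes \cite{Ba}. It is entire, $G_2=G$, $G_\beta(1)=1$, and
\begin{equation}\label{f.G}
G_\beta(z+1)=\Gamma(\kappa z)\,G_\beta(z),\qquad
G_\beta(z+\tau)=(2\pi)^{(\tau-1)/2}\tau^{1/2-z}\,\Gamma(z)\,G_\beta(z).
\end{equation}
We prove (Theorem \ref{t.main}) that for all $R>0$, and for either choice of sign,
\begin{equation}\label{f.main}
P_\beta^{(\alpha)}(R)=e^{-\beta R^2/8}\sum_{k=0}^\infty C_k^\pm\,e^{(\alpha-2k)R}\,R^{\rho_k}\,\Phi_k^\pm(R),
\end{equation}
where
\begin{align}
\rho_k&=\kappa k(\alpha-k)-\tfrac12\kappa\alpha(\alpha+1)+\tfrac12\alpha,\label{f.rho}\\
C_k^\pm&=e^{\pm i\pi k(\kappa k+\kappa-1)/2}\;4^{\kappa k(\alpha-k)}\;2^{(\kappa-1)\alpha}\;
\frac{G_\beta(1+k)\,G_\beta(1+\alpha-k)}{(2\pi)^{\alpha/2}} .\label{f.C}
\end{align}
The $\Phi_k^\pm$ are the lateral Borel sums of formal series $\Phi_k=\sum_{n\ge0}\varphi_{k,n}R^{-n}$. The coefficients $\varphi_{k,n}$ are polynomials in $\alpha$ and $\kappa$, given by the recursion (\ref{f.rec}) below. For instance,
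$$
\varphi_{k,0}=1,\qquad \varphi_{0,1}=\frac\alpha8\Big(1-4(\kappa-1)^2+\kappa(1-\kappa)(\alpha-1)\Big).
$$
The series (\ref{f.main}) converges for all $\alpha\in\C$ and $\Re R>0$. For the determinant it reads
\begin{equation}\label{f.two}
P^{(\alpha)}(R)=\frac{e^{-R^2/4}}{(2\pi)^{\alpha/2}}\sum_{k=0}^\infty(\pm i)^{k^2}4^{k(\alpha-k)}\,
\frac{G(1+k)\,G(1+\alpha-k)}{R^{k^2/2+(\alpha-k)^2/2}}\,e^{(\alpha-2k)R}\,\Phi_k^\pm(R),
\end{equation}
and (\ref{f.E}) is the leading behavior of the term $k=0$.

Borel summation is meant in the following sense. A series $\Phi=\sum\varphi_nR^{-n}$ \emph{has lateral Borel sums} if, for all large integers $M$,
$$
\widehat\Phi_M(\xi)=\sum_{n\ge0}\varphi_n\frac{\xi^{n+M}}{(n+M)!}
$$
converges near $0$ and continues analytically along the positive axis, passing below (respectively above) the points $2,4,6,\dots$, with boundary values $\widehat\Phi_M(\xi\mp i0)$ that are continuous and $O(e^{\eps\xi})$ for every $\eps>0$. The sums are
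$$
\Phi^\pm(R)=R^{M+1}\int_0^\infty e^{-R\xi}\,\widehat\Phi_M(\xi\mp i0)\,d\xi,\qquad\Re R>0 .
$$
They do not depend on $M$. We make no claim about summability in other directions.

\medskip

We turn to earlier work. Formula (\ref{f.E}) goes back to a conjecture of Tracy and Widom \cite{TW}. Deift, Krasovsky and Vasilevska \cite{DKV} extended it to $\Re\alpha>-1$, with relative error $O(1/R)$. For general $\beta$, Ram\'{\i}rez, Rider and Zeitouni \cite{RRZ} found the leading asymptotics up to a constant factor. Forrester \cite{F94,F13} evaluated this constant for integer $\alpha$ and conjectured its general value. His conjecture has just been proved by Liu and Zhang \cite{LZ}, again with relative error $O(1/R)$. Thus the value of $C_0^\pm$ is known, although we derive it anew.

The exponentially small terms have been studied for $\beta=2$ and integer $\alpha$. In that case $e^{R^2/4}P^{(\alpha)}(R)$ is the Toeplitz determinant $\det(I_{j-k}(R))_{j,k=1}^\alpha$ of the Gross--Witten--Wadia model, and (\ref{f.two}) reduces to the finite sum examined by Ahmed and Dunne \cite{AD}. For $\beta=2$ there is also a Painlev\'e III equation \cite{TW}, which places the problem within Costin's theory of Borel summation for nonlinear ordinary differential equations \cite{Co}. Formal expansions of a related shape were proposed for Painlev\'e tau functions in \cite{BLMST} and for their quantum versions in \cite{BST}. For general $\beta$ and $\alpha$ neither a determinant nor an ordinary differential equation is at hand. As far as we know, the summability, the convergence, and the constants $C_k^\pm$ with $k\ge1$ are new in this generality.

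\medskip

Our starting point is the backward equation of the diffusion used in \cite{RR,RRZ}. Rumanov \cite{Ru} recognized it as a quantum Painlev\'e III equation. We study it for complex $R$ and with an additional parameter $\nu$. The argument has four steps.

\emph{Step 1} (Sections \ref{s2} and \ref{s3}). The inverse Laplace transform of any solution $g$ is analytic except at $0,2,4,\dots$. Its jump at $2k$ is described by one number $c_k(g)$, and these numbers determine $g$.

\emph{Step 2} (Section \ref{s4}). We embed the solution which gives the gap probability into a meromorphic family $F_m$, $m\in\C$. Up to scalar factors this family is invariant under $m\mapsto m+\tau$, and an integral operator carries it into the family with $\alpha-\tau$ in place of $\alpha$.

\emph{Step 3} (Sections \ref{s5} and \ref{s6}). For integers $0\le m\le\alpha$, the solution $F_m$ is a multiple integral, from which we compute $c_k(F_m)$. When $\tau$ is irrational the integers are dense modulo $\tau$, so this determines $c_k(F_m)$ for all parameters. The answer involves Al-Salam--Chihara polynomials with base $q=e^{2\pi i\kappa}$.

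\emph{Step 4} (Section \ref{s7}). It follows that $F_m/c_0(F_m)$ is an entire function of the argument of these polynomials. Since $|q|=1$, every entire function has a convergent expansion in them. At $m=0$ this expansion is (\ref{f.main}).

Several tools are borrowed. Step 1 uses Ovsyannikov's method of scales of Banach spaces \cite{Tr}. Integral transformations of quantum Painlev\'e equations appear in \cite{NY}, and multiple integrals of the kind used in Step 3 appear in \cite{F94,Na}. Determining a function from two incommensurable shifts is Teschner's device from Liouville theory \cite{Te}.

\section{Notation and solvability results}\label{s2}

\subsection{Basic notation}

Let $\alpha,\nu\in\C$ and $b=\alpha+\tau\nu$. The gap probability will correspond to $\nu=\kappa-1$. With $D=z\partial_z$ we consider the equation
\begin{equation}\label{f.eq1}
R\partial_R\Psi=\cL\Psi,\qquad
\cL=2\kappa D^2-(2\kappa b+1)D+R\big((1-z^2)\partial_z+\alpha z\big).
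\end{equation}
We need two other forms of it. In the variables
$$
r=\frac R{2\kappa},\qquad p=\frac rz,\qquad w=rz
$$
we have $D=w\partial_w-p\partial_p$, and (\ref{f.eq1}) becomes
\begin{equation}\label{f.eq2}
\tau\,w\partial_w\Psi=\big(D^2+(p-b)D+w(\alpha-D)\big)\Psi .
\end{equation}
If instead we put $u=(1-z)/(1+z)$ and $\Psi=e^{\alpha R}(1+z)^\alpha g(R,u)$, we obtain
\begin{equation}\label{f.eq3}
\partial_Rg=-2Ng+R^{-1}\cB g,
\end{equation}
where
$$
N=u\partial_u,\qquad L=(1-u^2)\partial_u+\alpha u,\qquad
\cB=\tfrac\kappa2(L^2-\alpha^2)+(\nu+\tfrac12)(L-\alpha).
$$
Note that $Lu^n=nu^{n-1}+(\alpha-n)u^{n+1}$. We write $[f]_k$ for the coefficient of $u^k$ in $f$, and we set
$$
\rho_k=[\cB u^k]_k=\kappa k(\alpha-k)-\tfrac12\kappa\alpha(\alpha-1)-(\nu+\tfrac12)\alpha .
$$
For $\nu=\kappa-1$ this is (\ref{f.rho}).

The series $\tilde g_k=e^{-2kR}R^{\rho_k}\sum_{n\ge0}g_{k,n}(u)R^{-n}$ is a formal solution of (\ref{f.eq3}) if
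\begin{equation}\label{f.rec}
g_{k,0}=u^k,\qquad 2(N-k)\,g_{k,n+1}=(\cB-\rho_k+n)\,g_{k,n}\quad(n\ge0).
\end{equation}
This recursion has exactly one solution in power series in $u$. Indeed, the $n$-th equation determines $[g_{k,n+1}]_j$ for $j\neq k$, and the solvability of the next equation determines $[g_{k,n+1}]_k$. Each $g_{k,n}$ is a polynomial containing only powers $u^j$ with $|j-k|\le2n$. We define
$$
\varphi_{k,n}=g_{k,n}(1),\qquad\Phi_k=\sum_{n\ge0}\varphi_{k,n}R^{-n}.
$$
The series in (\ref{f.main}) are those with $\nu=\kappa-1$.

Let $H_s$ be the Hilbert space of power series in $u$ with norm $\|f\|_s^2=\sum(n+1)^{2s}|[f]_n|^2$, and put $H=H_1$. This space is compactly embedded in the disc algebra. A \emph{solution} will mean a holomorphic map $g$ from $\Re R>0$ into $H$ which satisfies (\ref{f.eq3}). We identify $g$ with the corresponding function $\Psi$, which is defined for $\Re z\ge0$. A family of solutions is called holomorphic if $g(R)\in H$ is holomorphic in the parameters for each $R$. It is called meromorphic if it is locally a holomorphic family divided by a scalar holomorphic function.

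\subsection{The initial value problem}

\begin{lemma}\label{l.ivp}
Let $R_0>0$ and $\Omega=\{|\arg(R-R_0)|<\pi/4\}\cup\{\Re R>2R_0\}$. For each $f\in H$ there is a unique holomorphic $g:\Omega\to H$ which satisfies (\ref{f.eq3}) and tends to $f$ in $H_{-1}$ as $R\to R_0$. Writing $g(R)=T(R,R_0)f$, we have
$$
\|T(R,R_0)\|\le(|R|/R_0)^{K_0},
$$
where $K_0$ is independent of $R,R_0$ and locally bounded in $\alpha,\nu,\kappa$. Moreover, $T(R,R_0)f$ is holomorphic in $\alpha,\nu$ and weakly continuous in $\kappa$.
\end{lemma}

\begin{proof}
In the orthonormal basis $(n+1)^{-s}u^n$ of $H_s$, the matrix of $L$ is a real antisymmetric tridiagonal matrix plus a bounded one. Hence, for $g\in H_{s+2}$,
$$
\langle\cB g,g\rangle_s=-\tfrac\kappa2\|Lg\|_s^2+O\big(\|Lg\|_s\|g\|_s+\|g\|_s^2\big).
$$
It follows that $\Re e^{i\psi}\langle\cB g,g\rangle_s\le C\|g\|_s^2$ whenever $\cos\psi\ge1/3$. Every point of $\Omega$ can be reached from $R_0$ by a segment in the sector, followed if necessary by a vertical segment leading away from the real axis on which $|\Im R|\ge\frac25\Re R$. Along this path $\Re dR\ge0$ and $\cos\arg(dR/R)\ge1/3$. As $N\ge0$, equation (\ref{f.eq3}) gives $d\log\|g\|_s\le3C\,d\log|R|$.

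With $s=-1$ this proves uniqueness. The same estimate holds for the compression of (\ref{f.eq3}) to the polynomials of degree at most $n$, uniformly in $n$. By Montel's theorem the solutions of these finite systems have a coefficientwise limit along a subsequence. Since $\cB$ is a band matrix, the limit solves the problem, and it obeys the bound. Holomorphy in $\alpha,\nu$ is inherited from the finite systems. Weak continuity in $\kappa$ follows from the bound, Montel's theorem and uniqueness.
\end{proof}

In particular, a solution is $O(|R|^{K_0})$ in every half-plane $\Re R\ge\eps$, and a solution which is $o(R^{K_0})$ as $R\downarrow0$ is zero.

\subsection{An intertwining operator}

On parameters and on objects depending on them, a prime will indicate that $\alpha$ is replaced by $\alpha'=\alpha-\tau$ while $\nu$ is kept. Thus $b'=b-\tau$. Define
\begin{equation}\label{f.S}
(\cS\Psi)(R,z)=r^b\int_0^\infty(1+zy)^{\alpha'}y^{-b}e^{-r(y+1/y)}\,\Psi(R,y)\,\frac{dy}y .
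\end{equation}
With $y=e^{-x}$, $v=\tanh(x/2)$ and $\phi(x)=\tau(\cosh x-1)$, this reads
\begin{equation}\label{f.S2}
(\cS g)(R,u)=r^b\int_\R 2^{-\alpha'}(1+e^{-x})^{\alpha+\alpha'}e^{bx}\,(1+uv)^{\alpha'}e^{-R\phi(x)}g(R,v)\,dx .
\end{equation}

\begin{lemma}\label{l.S}
$\cS$ maps solutions with parameters $(\alpha,\nu)$ to solutions with parameters $(\alpha',\nu)$.
\end{lemma}

\begin{proof}
The $H$-norm of $(1+uv)^{\alpha'}$ is $O(e^{C|x|})$, so (\ref{f.S2}) converges in $H$ for $\Re R>0$. Applying $\cL'$ to $(1+zy)^{\alpha'}$ in the variable $z$ or in the variable $y$ gives the same result. The remaining weight in (\ref{f.S}) is $\omega=p^be^{-p-w}$, where now $p=r/y$ and $w=ry$. Put $h=D\log\omega=p-w-b$. Then
$$
\cL=2\kappa(D^2+hD+\alpha w)-D,\qquad\cL'=2\kappa(D^2+hD+\alpha w)+D-2w .
$$
The transpose of $\cL$ with respect to $dy/y$ therefore satisfies
$$
\cL^{t}\circ\omega=\omega\,(\cL'+h+2w)=\omega\,\cL'-R\partial_R\omega .
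$$
Integration by parts now gives $R\partial_R\cS\Psi=\cL'\cS\Psi$. There are no boundary terms, because $\Psi$ and $D\Psi$ grow at most like powers of $y$ and $1/y$.
\end{proof}

\section{Several results about Borel transforms}\label{s3}

\subsection{Continuation past the singular points}

Let $g$ be a solution. Choose $\gamma$ with $\Re\gamma>K_0+3$ and $\Re(\gamma-\rho_k)>3$ for all $k$, which is possible since $\Re\rho_k\to-\infty$. Put
$$
\hat g(\xi)=\frac1{2\pi i}\int_{\Re R=1}e^{R\xi}R^{-\gamma}g(R)\,dR,\qquad\xi\in\R .
$$
By Lemma \ref{l.ivp} this is an $H$-valued $C^2$-function which vanishes for $\xi\le0$ and is $O(e^{\eps\xi})$ for every $\eps>0$. We have $g(R)=R^\gamma\int_0^\infty e^{-R\xi}\hat g(\xi)\,d\xi$, and (\ref{f.eq3}) says that $f=\hat g$ satisfies
\begin{equation}\label{f.bor}
(2N-\xi)\,\partial_\xi f=(\cB+1-\gamma)f .
\end{equation}

For $0\le t\le1/4$ let $\cX_t$ be the space of functions continuous on the disc $|u-t|\le1-t$ and holomorphic inside, with the maximum norm. All these discs contain $|u|\le1/2$ and the point $u=1$. Put $\cX=\cX_{1/4}$. Now fix $k\ge0$ and write
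$$
\eta=\xi-2k,\qquad\mu=\gamma-\rho_k-1,\qquad f^\perp=f-[f]_ku^k .
$$

\begin{lemma}\label{l.split}
For $|\eta|\le3/2$, equation (\ref{f.bor}) is equivalent to
\begin{equation}\label{f.split}
\partial_\eta f^\perp=A(\eta)f,\qquad\eta\,\partial_\eta[f]_k=\mu[f]_k-[\cB f^\perp]_k,
\end{equation}
where $A(\eta):\cX_t\to\cX_s$ is holomorphic in $\eta$ and has norm at most $C/(s-t)$ for $t<s$.
\end{lemma}

\begin{proof}
We have $A(\eta)f=(2N-\xi)^{-1}((\cB+1-\gamma)f)^\perp$, and only the bound needs proof. On the functions with $[f]_k=0$, the operator $(2N-\xi)^{-1}$ is bounded in $\cX_t$, uniformly in $t$ and $\eta$. This is clear for polynomials of degree less than $k$, and on multiples of $u^{k+1}$ the operator is $f\mapsto\frac12\int_0^1x^{-\xi/2-1}f(xu)\,dx$. Consequently $(2N-\xi)^{-1}(N+1)$ is bounded there as well.

Next, $\partial_uf=(N+1)\big((f-f(0))/u\big)$, and there are polynomials $\pi_0,\pi_1,\pi_2$ such that
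$$
\cB=\partial_u\circ\big(\pi_2\,(1-u)^2\partial_u+\pi_1\big)+\pi_0 .
$$
So it suffices to estimate $(1-u)^2\partial_u$. In the variable $\zeta=(1+u)/(1-u)$ this operator is $2\partial_\zeta$ and the discs are the half-planes $\Re\zeta\ge t/(1-t)$. Cauchy's inequality gives the bound.
\end{proof}

\begin{proposition}\label{p.jump}
\begin{enumerate}
\item[(a)] The series $\hat g_k=\sum_{n\ge0}g_{k,n}\,\eta^{\mu+n}/\Gamma(\mu+n+1)$ converges in $\cX$ for small $\eta$.
\item[(b)] As an $\cX$-valued function, $\hat g$ is real analytic off $2\Z$. Its restriction to $\eta<0$ continues through the lower half of a small disc around $\eta=0$ to a function $\hat g_-$ which is continuous at $\eta=0$.
\item[(c)] There is a number $c_k(g)$ such that $\hat g-\hat g_-=c_k(g)\,\hat g_k$ for small $\eta>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(b): The system (\ref{f.split}) has the form $\partial_\eta f=(A(\eta)+\eta^{-1}\Pi)f$, where $\Pi$ is bounded on all $\cX_t$. Solve it by Picard iteration along a path of length $\ell$. In a term with $n$ factors $A$, divide the passage from $\cX_0$ to $\cX_{1/8}$ into $n$ equal steps. This gives the majorant
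$$
\exp\Big(C\int\frac{|d\eta|}{|\eta|}\Big)\sum_{n\ge0}\frac{(8Cn\ell)^n}{n!},
$$
which is finite for small $\ell$. The same estimate gives uniqueness, and hence the analyticity of $\hat g$ off $2\Z$. Continuing from $-|\eta|$ to $\eta$ along a circular arc, we see that $\hat g_-$ exists and is bounded in $\cX_{1/8}$. This also applies to $\partial_\xi\hat g$, which satisfies (\ref{f.bor}) with $\gamma-1$ in place of $\gamma$. Thus $\hat g_-$ is Lipschitz continuous.

(a) and (c): On $\eta>0$ the function $f=\hat g-\hat g_-$ solves (\ref{f.split}) and is $O(\eta)$. Suppose that $f=O(\eta^a)$ in $\cX_t$ for some $a>0$. The first equation gives $f^\perp=O(\eta^{a+1})$ in every $\cX_s$ with $s>t$. If $a+1<\Re\mu$, the second equation then gives $[f]_k=O(\eta^{a+1})$. After finitely many steps we reach $f=O(\eta^{\Re\mu-1/2})$ in $\cX_{1/6}$. One more step shows that, for some constant $c$,
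$$
f=c\,\eta^\mu u^k+\mathcal Vf ,
$$
where
$$
\mathcal Vf=h-u^k\eta^\mu\int_0^\eta x^{-\mu-1}[\cB h(x)]_k\,dx,\qquad h(\eta)=\int_0^\eta A(x)f(x)\,dx .
$$
If $\|f\|_{\cX_t}\le|\eta|^a$ with $a\ge\Re\mu-1/2$, then $\|\mathcal Vf\|_{\cX_s}\le C|\eta|^{a+1}/((a+1)(s-t))$. So $\mathcal V^n$, acting from $\cX_{1/6}$ to $\cX$, gains a factor $(Cn|\eta|)^n/n!$. For small $\eta$ we conclude that $f=c\sum_n\mathcal V^n(\eta^\mu u^k)$.

The last series converges regardless of $g$, also for complex $\eta$. Its sum solves (\ref{f.bor}) and is $\eta^\mu$ times a holomorphic function with value $u^k$ at $\eta=0$. Inserting such a series into (\ref{f.bor}) gives the recursion (\ref{f.rec}). Hence the sum is $\Gamma(\mu+1)\hat g_k$.
\end{proof}

\subsection{Properties of the coefficients $c_k$}

\begin{lemma}\label{l.vert}
Let $R=1+iy$ and $y\to+\infty$.
\begin{enumerate}
\item[(a)] If $\chi\in C_c^\infty(2k-1,2k+1)$ equals $1$ near $2k$, then $R^\gamma\int e^{-R\xi}\chi\hat g\,d\xi$ has the asymptotic expansion $c_k(g)\,\tilde g_k$ in $\cX$. In particular, $c_k(g)$ does not depend on $\gamma$.
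\item[(b)] Suppose that $g$ has a complete asymptotic expansion which is a finite sum of terms $e^{-2jR}R^{\rho_j}$ times power series in $R^{-1/2}$. Then $c_k(g)$ is the coefficient of $e^{-2kR}R^{\rho_k}u^k$ in it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a): Since $\hat g$ is smooth off $2\Z$, we may shrink the support of $\chi$. Then $\hat g=\hat g_-+c_k(g)\,\hat g_k1_{\eta>0}$ on this support. For the first summand we push the path into the lower half-plane near $2k$ and integrate by parts, which gives $O(y^{-n})$ for every $n$. The second summand can be integrated term by term, by the standard expansion of a Fourier integral with an algebraic endpoint singularity.

(b): Multiplying $\hat g$ by $\chi$ convolves $R^{-\gamma}g$, as a function of $y$, with a Schwartz function. On polynomially bounded functions this preserves the property of being $O(y^{-n})$ as $y\to+\infty$. So we may replace $g$ by a long partial sum of its expansion. The transform of a term $e^{-2jR}R^{-a}$ is $(\xi-2j)_+^{a-1}/\Gamma(a)$. Up to $O(y^{-n})$, multiplication by $\chi$ therefore keeps the terms with $j=k$ and removes the others. Now apply (a).
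\end{proof}

\begin{corollary}\label{c.coef}
\begin{enumerate}
\item[(a)] $c_k$ is linear, and $|c_k(g)|\le C\|g(R_0)\|$ for each $R_0>0$. It is holomorphic along holomorphic families, and continuous in $\kappa$ along weakly continuous families.
\item[(b)] If $c_j(g)=0$ for all $j$, then $g=0$. A meromorphic family of solutions whose coefficients $c_j$ are all holomorphic is itself holomorphic.
\item[(c)] If $c_j(g)=0$ for $j<k$, then $g$ has the asymptotic expansion $c_k(g)\tilde g_k$ in $\cX$ as $R\to\infty$, $|\arg R|\le\pi/2-\eps$.
\item[(d)] If $c_j(g)=\delta_{jk}$ for all $j$, then the lateral Borel sum $\Phi_k^+$ exists, and the value of $g(R)$ at $u=1$ is $e^{-2kR}R^{\rho_k}\Phi_k^+(R)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a): Use Proposition \ref{p.jump}(c) at a fixed small $\eta>0$. The value $\hat g_-(2k+\eta)$ arises from $\hat g(2k-\eta)$ through the Picard series. This series, the series $\hat g_k$ and the integral defining $\hat g$ converge locally uniformly in the parameters. Recall also that weak convergence in $H$ implies convergence in $\cX_0$.

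(b)--(d): If $c_j(g)=0$, then $\hat g$ to the right of $2j$ is the continuation, passing below $2j$, of $\hat g$ to the left of $2j$. So if $c_j(g)=0$ for $j<k$, then $\hat g$ vanishes for $\xi<2k$ and equals $c_k(g)\hat g_k$ just to the right of $2k$. This gives the first part of (b), and Watson's lemma gives (c). For (d) take $\gamma=\rho_k+M+1$, so that $\hat g_k$ at $u=1$ is the series $\widehat\Phi_M$ of $\Phi_k$. Finally, suppose that a family as in (b) had a polar hypersurface. At a generic point of it, the leading Laurent coefficient would be a nonzero solution with all $c_j=0$, which is impossible.
\end{proof}

\begin{proposition}\label{p.Sc}
For every solution $g$,
$$
c_k'(\cS g)=2^\alpha(2\kappa)^{-b}\sqrt{2\pi\kappa}\;\Big(\frac\kappa4\Big)^k\prod_{j=0}^{k-1}(\alpha'-j)\cdot c_k(g).
$$
\end{proposition}

\begin{proof}
Take $\Re\gamma$ large, and use the exponent $\gamma+b$ for $\cS g$. By (\ref{f.S2}),
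$$
[\widehat{\cS g}(\xi)]_k=\int_\R e_k(x)\,\hat g(\xi-\phi(x),v)\,dx,\qquad
e_k(x)=2^\alpha(2\kappa)^{-b}\binom{\alpha'}kv^k\,(1+O(x)),
$$
where $e_k$ is smooth. A part of this integral which is cut off smoothly away from $x=0$ is smooth in $\xi$, as one sees by taking $\xi-\phi(x)$ as the variable of integration. Near $\xi=2k$, and modulo smooth functions, we may therefore insert a narrow cut-off $\chi_0(x)$ at $x=0$ and replace $\hat g$ by $\chi\hat g$. The resulting function of $\xi$ has compact support and, for the same reason, is smooth off $2k$. Taking Laplace transforms and using Lemma \ref{l.vert}(a) on both sides, we obtain an equality of asymptotic expansions for $R=1+iy$,
$$
c_k'(\cS g)\,[\tilde g_k']_k=c_k(g)\,R^b\int\chi_0(x)e_k(x)e^{-R\phi(x)}\,\tilde g_k(R,v)\,dx .
$$

We apply the method of stationary phase, in which $v$ counts as $R^{-1/2}$. The leading part of $\sum_ng_{k,n}(v)R^{-n}$ is then $h(v)=\sum_n[g_{k,n}]_{k-2n}v^{k-2n}R^{-n}$. By (\ref{f.rec}) it satisfies $\frac\kappa{4R}\partial_v^2h=(v\partial_v-k)h$. So $h$ is the monic Hermite polynomial of degree $k$ for the Gaussian weight $e^{-2Rv^2/\kappa}$, which is the leading part of $e^{-R\phi}$. The Gaussian mean of $v^kh$ is $k!\,(\kappa/4R)^k$, and $\int e^{-Rx^2/2\kappa}dx=\sqrt{2\pi\kappa/R}$. Since $\rho_k'=\rho_k+b-k-\frac12$, comparison of the leading terms proves the formula.
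\end{proof}

\section{Solutions with prescribed behavior at $R=0$}\label{s4}

\subsection{Formal series}

Put $\sigma(m)=\kappa m(m-b)$. We call $(\alpha,\nu,m)\in\C^3$ \emph{nonresonant} if $2m-b\notin\Q+\tau\Q$. In this case (\ref{f.eq2}) has a unique formal solution
$$
\cF_m=p^{\sigma(m)-m}w^{\sigma(m)}\sum_{i,j\ge0}f_{ij}\,p^iw^j,\qquad f_{00}=1 .
$$
Indeed, in the recursion $f_{ij}$ is multiplied by $\sigma(m)+j-\sigma(m+j-i)$, which vanishes only for $i=j=0$.

Let $U_m(p)=p^{-m}U(-m,1+b-2m,p)$, where $U$ is Tricomi's confluent hypergeometric function \cite[Ch.~13]{DLMF}. It is entire in $m$ and $b$. It is the Borel sum of its asymptotic series $\sum_l(-m)_l(m-b)_l(-p)^{-l}/l!$, and it is a smooth function of $1/p$ for $|p|\ge1$, $\Re p\ge0$.

\begin{lemma}\label{l.wall}
Let $(\alpha,\nu,m)$ be nonresonant and $m+\bar m=b$. Then
\begin{equation}\label{f.right}
\frac{\Gamma(m-\bar m)}{\Gamma(-\bar m)}\,\cF_m+\frac{\Gamma(\bar m-m)}{\Gamma(-m)}\,\cF_{\bar m}
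=\sum_{j\ge0}r^{2\sigma(m)+2j}\,V_j(p),
\end{equation}
where $V_0=U_m$ and $V_j$ is a linear combination of the $U_{m+i}$, $|i|\le j$. The coefficients are rational in the parameters and finite at nonresonant points.
\end{lemma}

\begin{proof}
In the variables $(r,p)$ we have $w\partial_w=\frac12r\partial_r$, $D=-p\partial_p$ and $w=r^2/p$. The identities
\begin{gather*}
\big(D^2+(p-b)D\big)U_m=\tau\sigma(m)U_m,\\
p^{-1}(\alpha-D)U_m=d(m)\,(U_{m+1}-U_m)+d(\bar m)\,(U_{m-1}-U_m),
\end{gather*}
with $d(m)=(\alpha-m)(m-b)/((2m-b)(2m+1-b))$, can be checked on the coefficients of the asymptotic series. They allow us to solve (\ref{f.eq2}) recursively by a series as on the right of (\ref{f.right}), dividing only by the numbers $\sigma(m)+j-\sigma(m+i)$.

By the connection formula for $U$, the function $U_m$ is $p^{-m}$ times an entire function plus $p^{-\bar m}$ times an entire function. The values of these two functions at $p=0$ are the two coefficients in (\ref{f.right}). Insert this decomposition for every $U_{m+i}$. Because $r^2=pw$, $|i|\le j$ and $m-\bar m\notin\Z$, the series splits into two formal solutions of the shape of $\cF_m$ and $\cF_{\bar m}$. Their uniqueness gives (\ref{f.right}).
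\end{proof}

If $\Psi^*(p,w)$ solves (\ref{f.eq2}) with $b$ replaced by
$$
b^*=2\alpha-b-\tau,
$$
then $p^{\sigma(\alpha)-\alpha}w^{\sigma(\alpha)}\Psi^*(w,p)$ solves (\ref{f.eq2}). This symmetry exchanges $z$ with $1/z$ and $m$ with $\alpha-m$. Hence Lemma \ref{l.wall} has a counterpart, with the roles of $p$ and $w$ exchanged, for
\begin{equation}\label{f.left}
\frac{\Gamma(\bar m-m)}{\Gamma(\bar m-\alpha)}\,\cF_m+\frac{\Gamma(m-\bar m)}{\Gamma(m-\alpha)}\,\cF_{\bar m},\qquad m+\bar m=b+\tau .
\end{equation}

We now form a series which can be grouped into pairs of either kind. Put
$$
m_{2i}=m+i\tau,\qquad m_{2i+1}=b-m-i\tau,\qquad\bF_m=\sum_{i\in\Z}a_i\cF_{m_i}.
$$
Here $a_0=1$, and the other $a_i$ are defined by moving away from $i=0$. In passing from $x=m_i$ to its neighbor $\bar x=m_{i\pm1}$, the coefficient is multiplied by
\begin{equation}\label{f.refl}
\frac{\Gamma(\bar x-x)\,\Gamma(-\bar x)}{\Gamma(x-\bar x)\,\Gamma(-x)}\quad\text{if }x+\bar x=b,\qquad
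\frac{\Gamma(x-\bar x)\,\Gamma(\bar x-\alpha)}{\Gamma(\bar x-x)\,\Gamma(x-\alpha)}\quad\text{if }x+\bar x=b+\tau .
\end{equation}
A nonresonant point is called \emph{regular} if all the numerators occurring here are finite. At such a point the terms with indices $2i,2i+1$ form a multiple of a combination (\ref{f.right}), and those with indices $2i-1,2i$ form a multiple of a combination (\ref{f.left}).

The series $\bF_m$ consists of multiples of monomials $p^{A_1}w^{A_2}$. Since $\Re\sigma(m_i)$ grows quadratically in $i$, each exponent takes only finitely many values with real part below any given bound $M$. Let $\bF^0$ be the sum of the terms with $\Re A_2<M$, and let $\bF^\infty$ be the sum of the terms with $\Re A_1<M$. Both sums converge, by Lemma \ref{l.wall} and its counterpart.

\subsection{The family $F_m$}

\begin{proposition}\label{p.F}
There is a family of solutions $F_m$, meromorphic in $(\alpha,\nu,m)\in\C^3$ and holomorphic at regular points, with the following property. At a regular point, for all large $M$ and for $0<r\le1$,
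\begin{equation}\label{f.app}
F_m(R,z)=\begin{cases}\bF^0+O(r^{M-C}),&0\le z\le1,\\ \bF^\infty+O(r^{M-C}z^{\Re\alpha}),&z\ge1,\end{cases}
\end{equation}
with $C$ independent of $M$. We have $F_m=a_iF_{m_i}$, and $F_m\ne0$ at regular points. If $m$, $m-\alpha$, $b-m$, $b-m-\alpha$ and $2m-b$ are all nonreal, then $F_m(R)$ is weakly continuous in $\kappa$.
\end{proposition}

\begin{proof}
Fix a regular point, and let $0<r\le1$ and $\Re z>0$. The exponents denoted by $C$ do not depend on $M$, but the implied constants may.

By Lemma \ref{l.wall}, $\bF^0$ is a finite sum of terms $r^{2A_2}V(p)$. Here $V$ is smooth in $1/p$ for $|p|\ge1$, and $p^{A_2}V(p)$ is a convergent series in the powers $p^{A_1}$. Put $\cE=R\partial_R-\cL$. Only the summand $w(\alpha-D)$ in (\ref{f.eq2}) changes $A_2$, so $\cE\bF^0$ is a sum of terms of the same kind with $M\le\Re A_2<M+1$. Therefore
$$
\cE\bF^0=O\big(r^{M-C}(1+|z|)^{M+C}\big),
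$$
and the same holds for the $z$-derivative. The symmetric estimates hold for $z^{-\alpha}\cE\bF^\infty$ as a function of $1/z$. Furthermore,
$$
D^j(\bF^0-\bF^\infty)=O\big(r^{M-C}(|z|+|z|^{-1})^{M+C}\big),\qquad j=0,1,2 .
$$
For $|p|,|w|\le1$ this is true because the terms with $\Re A_1<M$ and $\Re A_2<M$ cancel. For $|p|\ge1$, that is, $|z|\le r$, the functions $\bF^0=O(r^{-C})$ and $\bF^\infty=O(|p|^M|w|^{-C})$ obey the bound separately. The case $|w|\ge1$ is symmetric.

Choose a polynomial $\chi(u)$ such that $1-\chi$ vanishes to order $2M$ at $u=1$ and $\chi$ vanishes to order $2M$ at $u=-1$. Let $g_M$ correspond to $\Psi_M=\chi\bF^0+(1-\chi)\bF^\infty$. Since
$$
\cE\Psi_M=\chi\,\cE\bF^0+(1-\chi)\,\cE\bF^\infty+[\cE,\chi](\bF^0-\bF^\infty),
$$
the $H$-valued function $g_M$ satisfies (\ref{f.eq3}) up to an error which, together with its $u$-derivative, is $O(R^{M-C})$ on the unit disc. So the error is $O(R^{M-C})$ in $H$. By Duhamel's formula and Lemma \ref{l.ivp},
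$$
\|T(R,\eps)g_M(\eps)-g_M(R)\|=O(R^{M-C}),\qquad0<\eps\le R\le2\kappa .
$$
Using Lemma \ref{l.ivp} again, we see that for large $M$ the limit
$$
F_m(R)=\lim_{\eps\to0}T(R,\eps)g_M(\eps)
$$
exists locally uniformly in $\Re R>0$. It is a solution and satisfies (\ref{f.app}). It does not depend on $M$ or $\chi$, because two choices differ by a solution which is $o(R^{K_0})$. The relation $F_m=a_iF_{m_i}$ follows from $\bF_m=a_i\bF_{m_i}$. By (\ref{f.app}), $F_m$ has the nonzero asymptotic expansion $\bF_m$, so it is not zero.

Near any given point of $\C^3$ the construction works with a fixed $M$ and a fixed selection of terms. It then involves only finitely many gamma functions and denominators. Locally their poles lie on finitely many hyperplanes, all transversal to the $m$-direction, and off these hyperplanes the estimates are locally uniform. After multiplication by a product of affine functions, $T(R,\eps)g_M(\eps)$ is holomorphic in the parameters. By the maximum principle in $m$ it then converges uniformly near the given point. This proves the meromorphy. Under the last hypothesis of the proposition, the point stays regular and the estimates stay uniform when $\kappa$ varies slightly. Lemma \ref{l.ivp} then gives the continuity.
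\end{proof}

\begin{lemma}\label{l.dom}
Let $(\alpha,\nu,m)$ be real and regular. Suppose that $\sigma(m_i)\ge\sigma(m)$ and $\sigma(m_i)-m_i\ge\sigma(m)-m$ whenever $a_i\ne0$. Then $F_m/(p^{\sigma(m)-m}w^{\sigma(m)})$ is $O((1+p+w)^C)$ for $p,w>0$, $pw\le1$, and it tends to $1$ as $p,w\to0$.
\end{lemma}

\begin{proof}
By symmetry we may assume $z\le1$, so that $w\le r\le p$. Divide (\ref{f.app}) by the monomial. Then $\bF^0$ becomes a finite sum of terms $w^af(p)$ with $a\ge0$, where $f$ has polynomial growth and only nonnegative exponents at $p=0$. Since $m_i\ne m$ for $i\ne0$, both exponents vanish only for the leading term of $\cF_m$. The remainder becomes $O(r^{M-C}p^m)$, which is $O(r(1+p)^{|m|})$ for large $M$.
\end{proof}

\begin{proposition}\label{p.SF}
As meromorphic families,
$$
\cS F_m=\frac{\Gamma(m-b)\,\Gamma(b-2m)\,\Gamma(m-\alpha')}{\Gamma(2m-b)\,\Gamma(-\alpha')}\;F_m' .
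$$
In particular, $\cS F_0=\Gamma(b)F_0'$.
\end{proposition}

\begin{proof}
It suffices to consider generic points of the open subset of $\R^3$ given by
\begin{equation}\label{f.win}
b<-1,\qquad b^*<-1,\qquad0<2m-b<\tau .
\end{equation}
For a solution $\Psi$ define $h$ by $\Psi=e^{(p+w)/2}p^{\sigma(m)-m}w^{\sigma(m)}h$. Then (\ref{f.eq2}) becomes
$$
\big(D^2+(2m-b)D-\tau w\partial_w\big)h=Vh,\qquad
V=\frac{(p-w)^2}4-\frac{b+1}2\,p-\frac{b^*+1}2\,w\ \ge0 .
$$
The operator on the left generates a diffusion along which $pw$ decreases, while $\log p$ and $\log w$ are Brownian motions with the negative drifts $b-2m$ and $2m-b-\tau$. So $p,w\to0$ almost surely. If $h$ is bounded on $pw\le1$, then $h\exp(-\int V\,dt)$ is a bounded martingale. Therefore a solution for which $h$ is bounded there and tends to $0$ as $p,w\to0$ must vanish.

By (\ref{f.win}), no $m_i$ is closer than $m$ to $b/2$ or to $(b+\tau)/2$. Hence Lemma \ref{l.dom} applies, and for $\Psi=F_m$ the function $h$ is bounded with limit $1$. Put $\bar m=b-m$. The point $(\alpha',\nu,\bar m)$ also satisfies (\ref{f.win}), and $\sigma'(\bar m)=\sigma(m)+\bar m$. Substituting $y=s/z$ in (\ref{f.S}), we get
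$$
\frac{\cS F_m}{p^{\sigma'(\bar m)-\bar m}w^{\sigma'(\bar m)}}
=\int_0^\infty(1+s)^{\alpha'}s^{m-b-1}e^{-(w/s+ps)/2}\,h(w/s,ps)\,ds .
$$
By (\ref{f.win}) we have $0<m-b<-\alpha'$. So the right side is bounded and tends to a beta integral as $p,w\to0$. The uniqueness statement above gives
$$
\cS F_m=\frac{\Gamma(m-b)\,\Gamma(\bar m-\alpha')}{\Gamma(-\alpha')}\,F'_{\bar m}.
$$
Finally $m+\bar m=b'+\tau$, so the second factor in (\ref{f.refl}) converts $F'_{\bar m}$ into $F'_m$.
\end{proof}

\subsection{The gap probability}

We use the following result of \cite{RR}, in the form given in \cite[Sec.~2]{RRZ}. Let $\alpha>-1$ and $b=\alpha+1-\tau$, and let $W_t$ be a Brownian motion. Then $P^{(\alpha)}_\beta(R)$ is the probability that the diffusion
\begin{equation}\label{f.sde}
d\log p_t=\sqrt{2\kappa}\,dW_t+\kappa(b-p_t-w_t)\,dt,\qquad w_t=r^2e^{-t}/p_t,\qquad p_0=+\infty,
\end{equation}
never reaches $p=0$. (In the notation of \cite{RRZ}, $q(t)=\kappa p_t$, $a=\kappa b$ and $\lambda=R^2/4$.) By comparison of the drifts, $P^{(\alpha)}_\beta(R)$ is nondecreasing in $\alpha$.

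\begin{proposition}\label{p.gap}
Let $\nu=\kappa-1$, $\alpha>-1$ and $\alpha\notin\Q+\tau\Q$. Then $(\alpha,\nu,0)$ is regular, and $P_\beta^{(\alpha)}(R)=e^{-\beta R^2/8}F_0(R,z)|_{z=0}$.
\end{proposition}

\begin{proof}
The point is nonresonant. The factors $\Gamma(-\bar x)$ and $\Gamma(\bar x-\alpha)$ in (\ref{f.refl}) are $\Gamma(j\tau-b)$ and $\Gamma(1+j\tau)$ with $j\ge0$, and $\Gamma(j\tau-\alpha)$ and $\Gamma(j\tau)$ with $j\ge1$. All of them are finite.

We have $a_i=0$ for $i>0$. For $i<0$, either $m_i\ge\alpha+1$ or $m_i\le-\tau$, so that $\sigma(m_i)>0$ and $\sigma(m_i)-m_i=\kappa m_i(m_i-\alpha-1)\ge0$. Thus Lemma \ref{l.dom} applies, and we use it for $z\ge1$, where $p\le\min(r,w)$. For $z\le1$ we use (\ref{f.app}). The part of $\bF^0$ with $A_2=0$ is $U_0=1$, and every other term $r^{2A_2}V(p)$ is $O(\max(w,r^2)^{A_2})=O(r^{A_2})$. It follows that
$$
f=e^{-w-\kappa r^2}F_0
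$$
is bounded when $r$ is bounded, tends to $0$ as $w\to\infty$, and tends to $1$ as $r,w\to0$.

Since $b=\alpha+1-\tau$, equation (\ref{f.eq2}) turns into $\big(\kappa D^2+\kappa(p+w-b)D-w\partial_w\big)f=0$. Hence $f(p_t,w_t)$ is a bounded martingale for (\ref{f.sde}). It starts at $e^{-\kappa r^2}F_0|_{z=0}$, where $\kappa r^2=\beta R^2/8$, and it tends to $0$ if $p_t$ reaches $0$. The drift of $\log w_t$ is at least $\kappa w_t-\kappa b-1$. So from any state with $w\ge\eps$, the process $w_t$ explodes within unit time with a probability bounded below in terms of $\eps$. On the event that $p_t$ never reaches $0$ we therefore have $w_t\to0$ almost surely, and the martingale tends to $1$. Taking expectations completes the proof.
\end{proof}

\section{The case of integer parameters}\label{s5}

Put $q^x=e^{2\pi i\kappa x}$. Define monic polynomials $Q_k$ by $Q_{-1}=0$, $Q_0=1$ and
\begin{equation}\label{f.Q}
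YQ_k(Y)=Q_{k+1}(Y)+2q^k\cos(\pi\nu)\,Q_k(Y)+(q^k-1)(q^{k-1}-q^\alpha)\,Q_{k-1}(Y).
\end{equation}
Up to scaling these are Al-Salam--Chihara polynomials \cite[Sec.~14.8]{KLS}. We also set
\begin{gather*}
Y_m=e^{i\pi\nu}q^{\alpha-m}+e^{-i\pi\nu}q^m,\\
\lambda_k=e^{i\pi(k+\kappa k(k-1))/2}\,4^{\kappa k(\alpha-k)}\prod_{j=0}^{k-1}\frac{\Gamma(\kappa(j+1))}{\Gamma(\kappa(\alpha-j))\,(q^\alpha-q^j)} .
\end{gather*}
As a function of $\alpha$, $\lambda_k$ has no zeros, and its poles lie in the discrete set
$$
\Sigma=\{j+l\tau:\ j,l\in\Z,\ j\ge0,\ l\ge1\}.
$$

\begin{proposition}\label{p.int}
Let $\kappa$ be irrational, let $\nu\notin\R$, and let $\alpha=n$ and $m$ be integers with $0\le m\le n$. Then $(n,\nu,m)$ is regular, $c_0(F_m)\ne0$, and
$$
c_k(F_m)=\lambda_kQ_k(Y_m)\,c_0(F_m)\quad(0\le k\le n),\qquad
c_0(F_0)=\frac{2^{n\nu}}{(2\pi)^{n/2}}\prod_{j=0}^{n-1}\Gamma(\nu+1+\kappa j).
$$
\end{proposition}

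\begin{proof}
The numbers $2m-b$ and $m_{2i+1}$ are nonreal, and $m_{2i}\notin\Z$ for $i\ne0$. So the point is regular. Since $1/\Gamma(-m)=1/\Gamma(m-\alpha)=0$, we have $\bF_m=\cF_m$. We represent this series by an integral.

\emph{The integral.} Let $\Lambda$ be the curve $\theta=s-i\sin s$, $-3\pi/2\le s\le\pi/2$, prolonged at both ends by vertical half-lines going down. Orient both $\Lambda$ and $-\Lambda$ from left to right. For $\Im R>0$ put $I=\int\cW\,d\theta_1\cdots d\theta_n$, where
$$
\cW=R^{-n\nu}\prod_{j=1}^ne^{R\cos\theta_j-i\nu\theta_j}(1+ze^{-i\theta_j})\prod_{j<l}\Big(2\sin\frac{\theta_l-\theta_j}2\Big)^{2\kappa}.
$$
The first $n-m$ variables run over $\Lambda$ in increasing order, and the last $m$ run over $-\Lambda$ in increasing order. The power $(2\sin(\Delta/2))^{2\kappa}$ is positive on $(0,2\pi)$, with cuts going vertically down from the points of $2\pi\Z$. For two points on the same curve we take boundary values from within $0<\Re\Delta<2\pi$. In the upper half-plane the power equals $e^{i\pi\kappa}e^{-i\kappa\Delta}(1-e^{i\Delta})^{2\kappa}$. Its phase is thus $q$ on $(-2\pi,0)$ and $q^{-1}$ on $(2\pi,4\pi)$.

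Put $t_j=e^{i\theta_j}$ and $y_j=z/(t_j+z)$. Then
\begin{gather*}
D\cW=\cW\sum_jy_j,\qquad D^2\cW=\cW\Big(\sum_jy_j+\sum_{j\ne l}y_jy_l\Big),\\
t_j\partial_{t_j}\log\cW=\frac R2\Big(t_j-\frac1{t_j}\Big)-\nu-y_j+\kappa\sum_{l\ne j}\frac{t_j+t_l}{t_j-t_l}.
\end{gather*}
Together with $(y_l-y_j)(t_j+t_l)/(t_j-t_l)=y_j+y_l-2y_jy_l$, this gives
$$
(R\partial_R-\cL)\cW=\sum_jt_j\partial_{t_j}\big((1-2y_j)\cW\big).
$$
The function $\cW$ has integrable derivatives and vanishes when two variables meet. So the right side integrates to zero, and $I$ satisfies (\ref{f.eq1}). Since $I$ is a polynomial in $z$ of degree at most $n$, this is a linear system of ordinary differential equations in $R$. Thus $I$ extends to a solution in $\Re R>0$.

Because $\partial_{\theta_j}\cW$ also integrates to zero, we may translate $\Lambda$ downwards and $-\Lambda$ upwards. For small $R\in i\R_+$ translate both by $\log(2/|R|)$. Then $I$ appears as $p^{-m}$ times a function holomorphic in $(p,w)$ near $0$, times $R$ to the power
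$$
-n\nu+(n-m)(\nu-\kappa m)-m(\nu+\kappa(n-m))=2\sigma(m).
$$
Hence $I$ is a multiple of $\cF_m$. We show next that $I\ne0$. It follows that $\cF_m$ converges to a solution, and then the construction in Proposition \ref{p.F} gives $F_m=\cF_m$.

\emph{Its asymptotics.} Let $R=1+iy$, $y\to+\infty$. On both curves $\Re(i\cos\theta)\le0$, with equality only at the saddle points $-\pi,0$ of $\Lambda$ and $0,\pi$ of $-\Lambda$. Laplace's method gives an expansion as in Lemma \ref{l.vert}(b). The terms with exponential factor $e^{(n-2k)R}$ come from $l$ variables near $\pi$, $k-l$ variables near $-\pi$, and $n-k$ variables near $0$. There $\prod(1+ze^{-i\theta_j})$ is $(1+z)^nu^k$ to leading order.

Summing the phases over the relative orders of the variables from the two curves gives the Gaussian binomial coefficients $\qb{n-k}{m-l}_q$ at $0$ and $\qb kl_{1/q}$ at $\pm\pi$. Each order contributes Mehta's integral \cite{FW}
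$$
M_k=\int_{x_1<\dots<x_k}e^{-\sum x_j^2/2}\prod_{j<l}(x_l-x_j)^{2\kappa}\,dx=\prod_{j=1}^k\frac{\sqrt{2\pi}\,\Gamma(\kappa j)}{\Gamma(\kappa)},
$$
with the local variables scaled by $R^{-1/2}$ at $0$ and by $e^{i\pi/2}R^{-1/2}$ at $\pm\pi$. The powers of $R$ add up to $\rho_k$, and we obtain
\begin{gather*}
c_k(I)=e^{i\pi(k+\kappa k(k-1))/2}\,4^{\kappa k(n-k)}\,M_kM_{n-k}\,S_k,\\
S_k=\sum_le^{i\pi\nu(k-2l)}q^{-l(k-l)}\qb kl_q\qb{n-k}{m-l}_q .
\end{gather*}
In particular $c_0(I)=M_n\qb nm_q\ne0$, since $q$ is not a root of unity.

We have $\qb nk_q\qb kl_q\qb{n-k}{m-l}_q=\qb nm_q\qb ml_q\qb{n-m}{k-l}_q$. The $q$-binomial theorem therefore yields
$$
h(t):=\sum_{k=0}^nq^{k(k-1)/2}\qb nk_q\frac{S_k}{S_0}\,t^k=\prod_{j=0}^{n-m-1}(1+e^{i\pi\nu}q^jt)\prod_{j=0}^{m-1}(1+e^{-i\pi\nu}q^jt).
$$
Thus $(1+2t\cos\pi\nu+t^2)\,h(qt)=(1+Y_mt+q^nt^2)\,h(t)$. Comparing coefficients, we see that $\prod_{j=1}^k(q^j-1)$ times the $k$-th coefficient of $h$ satisfies (\ref{f.Q}) with $Y=Y_m$. This means that
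$$
Q_k(Y_m)=\frac{S_k}{S_0}\prod_{j=0}^{k-1}(q^n-q^j),
$$
and the formula for $c_k(F_m)$ follows.

\emph{The normalization for $m=0$.} Put $\zeta_j=Rt_j/2$ and let $R\to0$. If $\Re\nu$ is large, the loop described by the $\zeta_j$ can be opened into the line $\zeta=1+is$. With $A=\nu+1+\kappa(n-1)$ we get
\begin{align*}
\frac I{F_0}&=2^{-n\nu}\int_{s_1<\dots<s_n}\prod_{j=1}^n\frac{e^{1+is_j}}{(1+is_j)^{A}}\prod_{j<l}(s_l-s_j)^{2\kappa}\,ds\\
&=2^{-n\nu}\prod_{j=1}^n\frac{2\pi\,\Gamma(\kappa j)}{\Gamma(\kappa)\,\Gamma(A-\kappa(j-1))}.
\end{align*}
This evaluation is the limit $B\to\infty$ of the Cauchy form of Selberg's integral \cite[Sec.~1]{FW}, taken with the weight $(1+is)^{-A}((B-is)/(B+1))^{-B}$. The resulting value of $I/F_0$ extends to all $\nu$, because the loop integral is entire in $\nu$. Dividing $c_0(I)=M_n$ by it gives $c_0(F_0)$.
\end{proof}

\section{A formula for the coefficients}\label{s6}

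\begin{theorem}\label{t.conn}
For every $\kappa>0$ and $k\ge0$ we have the identities of meromorphic functions
\begin{gather}
c_k(F_m)=\lambda_k\,Q_k(Y_m)\,c_0(F_m),\label{f.conn}\\
c_0(F_0)=\frac{2^{\alpha\nu}}{(2\pi)^{\alpha/2}}\,\frac{G_\beta(b+\tau)}{G_\beta(\tau\nu+\tau)} .\label{f.c0}
\end{gather}
\end{theorem}

\begin{proof}
First let $\kappa$ be irrational. By Proposition \ref{p.int}, $c_0(F_m)$ is not identically zero. So
$$
\Delta_k(\alpha,\nu,m)=\frac{c_k(F_m)}{\lambda_k\,c_0(F_m)}-Q_k(Y_m)
$$
is meromorphic on $\C^3$. Since $q^\tau=1$, the term $Q_k(Y_m)$ has period $\tau$ in both $m$ and $\alpha$. The quotient has period $\tau$ in $m$, because $F_m=a_2F_{m+\tau}$. It also has period $\tau$ in $\alpha$. This follows from Propositions \ref{p.Sc} and \ref{p.SF}, together with
$$
\frac{\lambda_k'}{\lambda_k}=\Big(\frac\kappa4\Big)^k\prod_{j=0}^{k-1}(\alpha'-j).
$$
By Proposition \ref{p.int}, $\Delta_k$ is holomorphic and equal to zero at $(n,\nu,m)$ whenever $\nu\notin\R$ and $m,n$ are integers with $0\le m\le n$, $k\le n$. The translates of these pairs $(n,m)$ by $\tau\Z^2$ are dense in $\R^2$. Hence $\Delta_k$ vanishes identically.

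Next consider (\ref{f.c0}). When $\alpha$ is replaced by $\alpha'$, the left side is multiplied by $2^\alpha(2\kappa)^{-b}\sqrt{2\pi\kappa}/\Gamma(b)$, by Propositions \ref{p.Sc} and \ref{p.SF}. By (\ref{f.G}) the right side is multiplied by the same factor. The quotient of the two sides thus has period $\tau$ in $\alpha$. It equals $1$ for $\alpha=0,1,2,\dots$ and $\nu\notin\R$, by Proposition \ref{p.int}. So it equals $1$ identically.

Now let $\kappa$ be rational. On the open set where $\alpha$ and the five numbers listed in Proposition \ref{p.F} are nonreal, both sides of (\ref{f.conn}) are continuous in $\kappa$. Hence (\ref{f.conn}) holds there, and so everywhere. For (\ref{f.c0}) take $m=0$ and let $\alpha$, $b$ and $b-\alpha$ be nonreal. The only numerators in (\ref{f.refl}) with a real argument are then $\Gamma(j\tau)$, $j\ge1$. So this point also stays regular as $\kappa$ varies, and the same continuity argument applies.
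\end{proof}

\section{The final result}\label{s7}

From now on $\nu=\kappa-1$, so that $b+\tau=\alpha+1$. Induction in (\ref{f.Q}) gives
$$
Q_k(Y_0)=e^{i\pi\nu k}\prod_{j=0}^{k-1}(q^\alpha-q^j).
$$
Theorem \ref{t.conn} and the first relation in (\ref{f.G}) now show that
\begin{equation}\label{f.ck}
c_k(F_0)=C_0^+\lambda_kQ_k(Y_0)=C_k^+,
\end{equation}
with $C_k^+$ as in (\ref{f.C}). It remains to separate the individual terms of the expansion and to sum them.

\begin{proposition}\label{p.sum}
There are solutions $g_k^+$, entire in $\alpha$, with $c_j(g_k^+)=\delta_{jk}$. For every $\eps>0$,
\begin{equation}\label{f.small}
\big\|\,(C_k^+/C_0^+)\,g_k^+(R)\big\|=O(\eps^k),\qquad k\to\infty,
\end{equation}
locally uniformly in $\alpha\in\C$ and $\Re R>0$. If $\alpha\notin\Sigma$ and $(\alpha,\nu,0)$ is regular, then $F_0=\sum_kC_k^+g_k^+$.
\end{proposition}

\begin{proof}
At a regular point with $\alpha\notin\Sigma$ we have $c_0(F_m)\ne0$, since otherwise (\ref{f.conn}) and Corollary \ref{c.coef}(b) would give $F_m=0$. So $X=F_m/c_0(F_m)$ is a meromorphic family in $(\alpha,m)\in\C^2$, and
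$$
c_k(X)=\lambda_kQ_k(Y_m).
$$
By Corollary \ref{c.coef}(b), $X$ has poles only on the lines $\alpha\in\Sigma$, and it depends on $m$ only through $Y=Y_m$. The map $m\mapsto Y_m$ is onto $\C$. It is locally invertible except over two points, and there the singularities of $X$ are removable. Thus $X$ is an entire function of $Y$,
$$
X=\sum_{n\ge0}X_nY^n .
$$
The $X_n$ are solutions and are meromorphic in $\alpha$, with the order of each pole bounded independently of $n$. By Cauchy's inequality, $\|X_n(R)\|=O(\eps^n)$ for every $\eps>0$, locally uniformly in $\alpha\notin\Sigma$ and in $R$.

Write $Y^n=\sum_{k\le n}t_{nk}Q_k(Y)$. Because $|q|=1$, the coefficients in (\ref{f.Q}) are bounded in $k$. With $K=5+2|q^\alpha|$, induction gives
$$
\sum_k|t_{nk}|\le K^n,\qquad|Q_k(Y)|\le(K+|Y|)^k .
$$
Hence $Z_k=\sum_{n\ge k}t_{nk}X_n$ is a solution, $\|Z_k(R)\|=O(\eps^k)$ for every $\eps>0$, and
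\begin{equation}\label{f.X}
X=\sum_{k\ge0}Q_k(Y)\,Z_k .
\end{equation}
Now $c_j(X_n)$ is $\lambda_j$ times the coefficient of $Y^n$ in $Q_j$. Therefore $c_j(Z_k)=\lambda_j\delta_{jk}$. The family $g_k^+=Z_k/\lambda_k$ is meromorphic in $\alpha$ and has constant coefficients $c_j$. By Corollary \ref{c.coef}(b) it is entire.

By (\ref{f.ck}), $(C_k^+/C_0^+)g_k^+=Q_k(Y_0)Z_k$. This proves (\ref{f.small}) locally uniformly off $\Sigma$. The quotient $C_k^+/C_0^+$ is entire in $\alpha$ by (\ref{f.G}), and $\Sigma$ is discrete, so the maximum principle extends (\ref{f.small}) to all $\alpha$. The last assertion is (\ref{f.X}) at $Y=Y_0$.
\end{proof}

\begin{theorem}\label{t.main}
Let $\beta>0$.
\begin{enumerate}
\item[(a)] For all $\alpha\in\C$ and $k\ge0$, the series $\Phi_k$ has lateral Borel sums $\Phi_k^\pm(R)$ in $\Re R>0$. They are entire in $\alpha$.
\item[(b)] The series
$$
e^{-\beta R^2/8}\sum_{k=0}^\infty C_k^\pm\,e^{(\alpha-2k)R}\,R^{\rho_k}\,\Phi_k^\pm(R)
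$$
converges for all $\alpha\in\C$ and $\Re R>0$, and both signs give the same sum. Its $k$-th term is $O(\eps^k)$ for every $\eps>0$, locally uniformly in $\alpha$ and $R$, even after division by $G_\beta(1+\alpha)$. As $R\to\infty$ with $|\arg R|\le\pi/2-\eps$, the tail $\sum_{k\ge K}$ has the asymptotic expansion $C_K^\pm e^{-\beta R^2/8+(\alpha-2K)R}R^{\rho_K}\Phi_K$.
\item[(c)] For $\alpha>-1$ and $R>0$ the sum equals $P_\beta^{(\alpha)}(R)$. For $\beta=2$ and $R>0$ it equals $\det(I-B_\alpha)|_{L^2[0,R]}$ for all complex $\alpha$ with $\Re\alpha>-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the upper sign first. Corollary \ref{c.coef}(d), applied to $g_k^+$, gives (a) and shows that the value of $g_k^+$ at $u=1$ is $e^{-2kR}R^{\rho_k}\Phi_k^+(R)$. The convergence in (b) is then (\ref{f.small}). The statement on the tails follows from Corollary \ref{c.coef}(c), applied to $\sum_{k\ge K}C_k^+g_k^+$.

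The point $u=1$ corresponds to $z=0$. So Propositions \ref{p.gap} and \ref{p.sum} give (c) for $\alpha>-1$, $\alpha\notin\Q+\tau\Q$. These values are dense, the sum is continuous in $\alpha$, and $P_\beta^{(\alpha)}(R)$ is monotone in $\alpha$. Hence the equality holds for all $\alpha>-1$. For $\beta=2$ it extends to $\Re\alpha>-1$, because the determinant is analytic there \cite[Thm.~5.1]{E}.

Finally, the $\varphi_{k,n}$ are polynomials in $\alpha$ with real coefficients. Complex conjugation of $\alpha$, of $R$ and of the values therefore turns each statement for the upper sign into the one for the lower sign. The two sums agree for $\alpha>-1$ and $R>0$, and hence everywhere.
\end{proof}

\end{document}
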